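# A Polynomial Lower Bound for Solving Sparse Linear Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

A system of $N$ linear equations with $O(N)$ nonzero coefficients can be solved with $O(N^2)$ arithmetic operations, a bound that goes back to the 1950s. Dense systems and planar systems are much cheaper relative to their size: with $m$ nonzero coefficients they cost $m^{\omega/2+o(1)}$ operations, and $\omega/2\le 9/8$. It is natural to hope that all sparse systems can be solved this quickly.

We show that they cannot. There is an explicit sparsity pattern, with at most three entries in each row and column, on which every algebraic solver over the reals needs $N^{1.4}$ operations. The bound holds for symmetric, diagonally dominant, well-conditioned systems. It also holds for approximate solvers whose operation count does not depend on the accuracy.

The proof has two steps. We first show that a solver for one right-hand side can be made to push about $\sqrt N$ vectors through a sparse linear network, at a constant factor more cost. We then prove a lower bound for that task by a geometric argument. The second step uses, as a black box, a recent theorem of OpenAI on the asymptotic spectrum of tensors.

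## 1 Introduction

In 1952, Hestenes and Stiefel [HS52] introduced the conjugate gradient method. In exact arithmetic it solves an $N\times N$ positive definite system $Ax=b$ with $N$ matrix-vector products. This takes $O(N^2)$ operations when $A$ has $O(N)$ nonzero entries. Wiedemann [Wie86] later obtained essentially the same count for general sparse matrices over finite fields. To our knowledge, the exponent $2$ has never been improved for general sparse systems.

Faster algorithms are known in two regimes. In the first, the pattern of $A$ is special. Nested dissection [LRT79, AY13] solves planar systems with $N^{\omega/2+o(1)}$ operations, where $\omega$ is the exponent of matrix multiplication. This is also the cost of a dense system with $N$ coefficients. In the second, the solution is approximate. Spielman and Teng [ST14] solve sparse symmetric diagonally dominant systems to accuracy $\delta$ in time $\tilde O(N\log(1/\delta))$.

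Two questions follow. Can every sparse system be solved as quickly as a planar one? Can a fast solver avoid the dependence on $\delta$?

Earlier evidence of hardness mostly restricts the algorithm or compares problems. There are lower bounds for algorithms that access $A$ only through matrix-vector products [BHSW20], and reductions between classes of linear systems [KZ17, BV21].

For unrestricted algebraic algorithms, the closest result we know is due to Andrews [And22]. He showed that every nonzero multiple of the determinant of a dense matrix is as hard to approximate as matrix multiplication. Recent preprints show that $\omega=9/4$ (see [OAI26a] for the upper bound, and [ETG26, Section 5] for an account of the lower bound). Together these give a lower bound of about $N^{9/8}$, by embedding a dense $\sqrt N\times\sqrt N$ system. Such an embedding cannot show that sparse systems are harder than dense systems with the same number of coefficients.

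In this paper we answer both questions negatively for algebraic algorithms.

## 2 Our Results

Our model is the *algebraic computation tree* over $\mathbb R$. Each step is an operation $+,-,\times,\div$ or a sign test, and arbitrary real constants may be used. This covers pivoting and any preprocessing that depends only on the sparsity pattern.

Let $\mathcal L$ be a linear space of square matrices. We say that *systems in $\mathcal L$ can be solved in $s$ steps* if there is a nonempty open set $U$ of pairs $(A,b)$, with $A\in\mathcal L$ invertible, that has the following property. For every $\delta>0$, some tree of depth at most $s$ outputs a vector within $\delta$ of $A^{-1}b$ on every input in $U$. An exact solver is a special case.

### 2.1 General Sparse Systems

**Theorem 2.1.** *For every sufficiently large $N$ there is an explicit $N\times N$ sparsity pattern, with at most three positions in each row and column, such that the space $\mathcal G_N$ of matrices with this pattern has the following property. If systems in $\mathcal G_N$ can be solved in $s$ steps, then $s\ge N^{1.4}$.*

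### 2.2 Diagonally Dominant Systems

Let $\mathcal S_N$ be the space of symmetric matrices
$$\begin{pmatrix}\Delta&A\\A^\top&\Delta'\end{pmatrix},\qquad A\in\mathcal G_N,\quad \Delta,\Delta'\text{ diagonal}.$$

**Theorem 2.2.** *For sufficiently large $N$, if systems in $\mathcal S_N$ can be solved in $s$ steps, then $s\ge N^{1.4}$.*

The open set $U$ is arbitrary. For instance, it may consist of diagonally dominant matrices with nonpositive off-diagonal entries and condition number below $2$. These are graph Laplacians with one row and column deleted. Simple iteration solves them to accuracy $\delta$ in $O(N\log(1/\delta))$ steps, yet solving them exactly takes $N^{1.4}$ steps.

### 2.3 Multiples of a Sparse Determinant

Both theorems follow from one statement about polynomials. Here $\underline L$ denotes border multiplicative complexity over $\mathbb C$ (Section 4.1), and we allow the matrices to have complex entries.

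**Theorem 2.3.** *Let $\mathcal L$ be $\mathcal G_N$ or $\mathcal S_N$. Every nonzero polynomial $Q$ on $\mathcal L$ that vanishes on all singular matrices in $\mathcal L$ satisfies $\underline L(Q)\ge\Omega(N^{1.4001})$.*

No bound on the degree of $Q$ is needed. Theorem 2.3 also implies that testing singularity of a sparse complex matrix takes $N^{1.4}$ steps (Corollary 8.1).

### 2.4 Scope

All three theorems rest on Theorem 4.1, which comes from a recent preprint [OAI26b] and which we do not reprove. Everything else we use is classical or proved here.

We do not determine the true exponent, which lies between $1.4$ and $2$. The hard polynomial in our reduction has circuits of size about $N^{3/2}$, so this reduction cannot go beyond $3/2$. Our proof needs characteristic zero, and it says nothing about bit complexity.

## 3 Technique Overview

### 3.1 The Hardness Is in the Denominator

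Our lower bound method applies to polynomials of constant degree. The low-degree Taylor terms of $(I-B)^{-1}b$ are $b,Bb,B^2b,\dots$, and these are all cheap. We therefore use the denominator of the rational function that the solver computes. It is a multiple of the determinant, but the cofactor is unknown and may have exponential degree.

### 3.2 From One Vector to $\sqrt N$ Vectors

Let $M(y)$ be an $r\times r$ product of a constant number of sparse rectangular matrices, with $N$ nonzero entries in total and $r\approx\sqrt N$. The obvious way to compute $M(y)$ pushes $r$ vectors through the product, at cost $N^{3/2}$.

For a dense matrix $D$ of new variables, $\det(D-M(y))$ is the determinant of a sparse matrix of order $O(N)$. We expand the solver's denominator near the locus $D=M(y)$. Its leading term is a form in $D-M(y)$ whose Hessian is invertible, whatever the cofactor is. This lets us recover the Taylor coefficients of $M$ one degree at a time.

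Newton iteration on an unknown multiple was used by Bürgisser [Bür04]. Degenerating a multiple of the determinant to a product of principal minors is due to Andrews and Forbes [AF22] and Andrews [And22].

### 3.3 Reduction to Geometry

We choose $M$ so that $\operatorname{tr}M$ is a tensor network shaped like a thick ring with one narrow neck. The theorem of [OAI26b] lets us place the indices of a tensor in Euclidean space and charge each wire for its length. This has been used for linear circuits [Tom26], and spectral points have been used for noncommutative circuits [NC26].

We stretch each wire of the ring along a line through the origin. A small circuit writes $\operatorname{tr}M$ as a short sum of products of three polynomials. Each factor can be prepared at one point and sent out along wires. If all three points are at the origin, the total length equals that of the ring. The wires leaving a factor pull its point in their directions, so moving the point saves length. This is a contradiction unless the sum has many terms.

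### 3.4 Choosing the Directions

A commutative circuit may split the ring into arbitrary subsets, so the pull must be large for every balanced split. If all wires are parallel, the two ends of an arc cancel. If distant wires are orthogonal, an arc ending at the neck feels only a weak pull.

We mix three components: a constant direction opposed to the neck, a direction that rotates once around the ring, and a direction that is orthogonal at distant points. The balance among them gives the exponent $1.4$.

## 4 Preliminaries

### 4.1 Arithmetic Circuits

For a tuple $f$ of complex polynomials, $L(f)$ is the least number of multiplications in a division-free circuit for $f$. Constants and linear combinations are free. We write $\underline L(f)\le s$ if $f$ is a coefficientwise limit of tuples with $L\le s$. Such tuples have degree at most $2^s$, so the limit is taken in a finite-dimensional space.

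The condition $\underline L\le s$ is closed under limits and affine substitutions. The measure $\underline L$ is subadditive under composition and concatenation of tuples. By the Baur–Strassen theorem [BS83] and continuity, $\underline L(\nabla f)\le3\underline L(f)$ for a single polynomial $f$.

### 4.2 Tensors and Spectral Points

Let $\mathcal P$ be a finite set. A *tensor on $\mathcal P$* is an element of $\bigotimes_{p\in\mathcal P}V_p$, where the $V_p$ are finite-dimensional complex vector spaces. We often describe a tensor by *placing* its factors, called *registers*, at points of $\mathcal P$. Then $V_p$ is the tensor product of the registers placed at $p$, or $\mathbb C$ if there are none.

A *restriction* applies a linear map to each $V_p$. A *degeneration* is a limit of restrictions. A *spectral point* is a nonnegative function $\Phi$ on tensors that is additive under direct sum, multiplicative under Kronecker product, monotone under restriction, and equal to $1$ on the scalar tensor $1$. Spectral points are also monotone under degeneration [Str87, Str88].

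A *wire* of dimension $m$ between $p$ and $q$ is the tensor $\sum_{j=1}^m e_j\otimes e_j$, with its two registers placed at $p$ and $q$.

**Theorem 4.1** ([OAI26b, Theorems 1.1 and 1.2]). *Let $\mathcal P$ be a finite set of at least two points in a Euclidean space. There are a spectral point $\Phi$ of tensors on $\mathcal P$ and a constant $c>0$ such that every wire of dimension $m$ between $p,q\in\mathcal P$ has value $m^{c\|p-q\|}$.*

This is the existence of *spectral flats*, restricted to finitely many points and normalized to be additive. Tomar [Tom26] restates the planar case as a hypothesis. We need flats of arbitrary finite dimension.

**Lemma 4.2.** *Place the three registers of $\sum_{j=1}^s e_j\otimes e_j\otimes e_j$ at points of $\mathcal P$ that form a triangle of perimeter at most $1$. The resulting tensor has value at most $(3\sqrt s)^c$.*

*Proof.* Put a wire of dimension $m=\lceil2\sqrt s\rceil\le3\sqrt s$ on each side of the triangle. Their product is the $m\times m$ matrix multiplication tensor, and it has value at most $m^c$. It degenerates to a diagonal tensor with at least $3m^2/4\ge s$ terms [Str87]. ∎

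## 5 From a Solver to a Matrix Product

### 5.1 Extracting a Denominator

**Lemma 5.1.** *If systems in $\mathcal L$ can be solved in $s$ steps, then some nonzero polynomial $Q$ on $\mathcal L$ vanishes on all singular matrices and has $\underline L(Q)\le4s$.*

*Proof.* Along any path of a tree, keep each value as a numerator and a denominator. This costs at most three multiplications per step. Let $Q$ be the product of the denominators of the distinct outputs. The output vector is then $X/Q$ for a polynomial vector $X$, and $L(Q)\le4s$. The polynomial $Q$ is nonzero at every input that follows the path.

The degrees of $Q$, $X$ and $AX-Qb$ are bounded in terms of $s$. Let $m$ be the dimension of the space of polynomials in $(A,b)$ obeying this degree bound. Choose $3^sm$ generic points of $U$, so that no nonzero polynomial in this space vanishes on $m$ of them.

A tree has at most $3^s$ leaves, so for each $\delta$ some $m$ of these points follow a common path. Let $(X_\delta,Q_\delta)$ belong to that path, scaled so that its coefficient vector has norm $1$. Along a suitable sequence $\delta\to0$, the $m$ points stay the same and $(X_\delta,Q_\delta)$ converges to some $(X,Q)\ne0$.

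At these points $\|X_\delta-Q_\delta A^{-1}b\|\le\delta|Q_\delta|$. Hence $AX-Qb$ vanishes there, and so $AX=Qb$ identically. We have $Q\neq0$, since otherwise $X=0$ as well.

If $A$ is singular, the identity forces $Q(A,b)=0$ for all $b$ outside the column space of $A$, and hence for all $b$. Fix a value of $b$ for which $Q$ is not identically zero in $A$. ∎

**Lemma 5.2.** *Let $Q\ne0$ vanish on the singular matrices of $\mathcal L$. Let $z\mapsto\mathcal A(z)$ be an affine map into $\mathcal L$ with $\det\mathcal A\not\equiv0$. Then some polynomial $\tilde Q(z)\neq0$ vanishes wherever $\mathcal A(z)$ is singular, and $\underline L(\tilde Q)\le\underline L(Q)$.*

*Proof.* By the Nullstellensatz, $\det$ divides a power $Q^k$. Choose $B\in\mathcal L$ with $Q(\mathcal A(0)+B)\ne0$. Let $\tilde Q(z)$ be the lowest nonzero coefficient of $Q(\mathcal A(z)+\varepsilon B)$ as a polynomial in $\varepsilon$.

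Lowest coefficients multiply, so $\det\mathcal A$ divides $\tilde Q^k$. Also, $\tilde Q$ is a limit of scalar multiples of affine substitutions into $Q$. ∎

### 5.2 Removing the Cofactor

**Lemma 5.3.** *Let $r\ge2$, and let $q\ne0$ be a homogeneous polynomial on $r\times r$ matrices that is divisible by $\det$. Then the Hessian of $q$ is invertible at some point.*

*Proof.* The counterexamples of a given degree form a closed subset of a projective space. This subset is stable under left and right multiplication of the argument by invertible matrices. Suppose it is nonempty. By the Borel fixed point theorem, it contains a form $q$ that changes only by a scalar when its argument is multiplied on the left by a lower triangular matrix or on the right by an upper triangular matrix.

A generic matrix has an LDU decomposition. Hence $q$ is a constant times $\prod_i\Delta_i^{m_i}$, where $\Delta_i$ is the $i$-th leading principal minor and the $m_i$ are integers. The $\Delta_i$ are distinct irreducible polynomials, so all $m_i\ge0$ and $m_r\ge1$.

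Put $\lambda_j=\sum_{i\ge j}m_i\ge1$. Expanding $\log\Delta_i(I+X)$ shows that the quadratic part of $q(I+X)/q(I)$ is
$$\frac12\Big(\sum_j\lambda_jX_{jj}\Big)^2-\frac12\sum_{j,k}\lambda_{\max(j,k)}X_{jk}X_{kj}.$$
This form is nondegenerate on each pair $X_{jk},X_{kj}$ with $j\ne k$. On the diagonal entries its matrix is $\lambda\lambda^\top-\operatorname{diag}(\lambda)$. The determinant of this matrix is $\pm(\sum_j\lambda_j-1)\prod_j\lambda_j\neq0$. So the Hessian at $I$ is invertible, a contradiction. ∎

**Theorem 5.4.** *Let $M(y)$ be an $r\times r$ matrix of polynomials of degree at most $d$, with $r\ge2$. Suppose that $Q(y,D)\ne0$ vanishes wherever $D-M(y)$ is singular. Then the tuple of all entries of $M$ satisfies $\underline L(M)\le4^d\underline L(Q)$.*

*Proof.* Let $s=\underline L(Q)$. The polynomial $Q(y,M(y)+W)$ is nonzero and divisible by $\det W$. Let $m$ be the lowest degree in $W$ that occurs in it. Choose $y_0$ at which the part of degree $m$ in $W$ is a nonzero form $q(W)$. This form is divisible by $\det W$. By Lemma 5.3, it has an invertible Hessian $H$ at some point $W_0$.

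Write $M(y_0+y)=\sum_{k=0}^dM_k(y)$, where $M_k$ is homogeneous of degree $k$. Put $s_k=\underline L(M_0,\dots,M_k)$, so that $s_0=0$. For $k\ge1$,
$$\lim_{\varepsilon\to0}\ \varepsilon^{-km}\,Q\Big(y_0+\varepsilon y,\ \sum_{j<k}\varepsilon^jM_j(y)+\varepsilon^kW\Big)=q\big(W-M_k(y)\big).$$
Indeed, the second argument of $Q$ differs from $M(y_0+\varepsilon y)$ by $\varepsilon^k(W-M_k(y))+O(\varepsilon^{k+1})$. So the right side has border complexity at most $s+s_{k-1}$.

Take its gradient in $W$ and set $W=W_0$. This gives $\nabla q(W_0-M_k(y))$ at cost at most $3(s+s_{k-1})$. Next,
$$\lim_{\varepsilon\to0}\varepsilon^{-k}\big(\nabla q(W_0-M_k(\varepsilon y))-\nabla q(W_0)\big)=-H\,M_k(y).$$
Applying the constant linear map $-H^{-1}$ is free. Therefore $s_k\le4s_{k-1}+3s$, which gives $s_d\le4^ds$. Finally, $M(y)=\sum_kM_k(y-y_0)$. ∎

## 6 Lower Bounds for Tensor Networks

A *network* is a directed graph without loops. Its vertices $1,\dots,d$ are called *gates*, and each edge $e$ has a weight $w_e\in\{\frac12,1\}$. For a perfect square $n$, edge $e$ carries a label from $[n^{w_e}]$. Gate $i$ has a group of variables $y_{i,\tau}$, one for each labeling $\tau$ of its incident edges. The *network polynomial* is
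$$F_n=\sum_\sigma\prod_{i=1}^dy_{i,\sigma|_i},$$
where $\sigma$ ranges over labelings of all edges.

Give the gates nonnegative *masses* that sum to $1$ and are each at most $\frac12$. An ordered partition $\pi=(S_1,S_2,S_3)$ of the gates is *balanced* if each part has mass at most $\frac12$. Parts may be empty.

### 6.1 Decomposing a Circuit

For a polynomial $g$ and a set $S$ of gates, let $[g]_S$ be the part of $g$ that has degree one in each group of $S$ and degree zero in the other groups. The next lemma is a form of the classical decomposition of [Hya79, VSBR83].

**Lemma 6.1.** *If $L(G)\le s$, then*
$$[G]_{[d]}=\sum_{\pi\text{ balanced}}\ \sum_{j=1}^sg_{\pi,j,1}\,g_{\pi,j,2}\,g_{\pi,j,3},$$
*where $g_{\pi,j,i}=[g_{\pi,j,i}]_{S_i}$.*

*Proof.* Call a set *heavy* if its mass exceeds $\frac12$. Let the multiplications of the circuit be $\ell_j\cdot\ell_j'$ for $j\le s$. Let $J$ be the ideal generated by the products $[\ell_j]_{S_1}[\ell_j']_{S_2}$ in which $S_1,S_2$ are disjoint, neither is heavy, and their union is heavy.

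We claim that $[g]_S\in J$ for every value $g$ in the circuit and every heavy $S$. For variables and constants, $[g]_S=0$. The claim is preserved by linear combinations. For a product,
$$[\ell_j\ell_j']_S=\sum_{S_1\sqcup S_2=S}[\ell_j]_{S_1}[\ell_j']_{S_2}.$$
Each term is a generator or has a factor that lies in $J$ by induction. This proves the claim.

Now write $[G]_{[d]}$ in terms of the generators, and keep the part that has degree one in every group. The coefficient of each generator then involves exactly the groups outside $S_1\cup S_2$. These form a set of mass less than $\frac12$. ∎

### 6.2 Forces

Assign to each edge $e$ a unit vector $u_e$ in a Euclidean space. The *force* on a set $S$ of gates is
$$f(S)=\sum_ew_e\big(\mathbf 1_S(\operatorname{tail}e)-\mathbf 1_S(\operatorname{head}e)\big)u_e.$$
For a partition $\pi$, define
$$V(\pi)=\max_\mu\Big(\mu_2\mu_3\|f(S_1)\|^2+\mu_3\mu_1\|f(S_2)\|^2+\mu_1\mu_2\|f(S_3)\|^2\Big),$$
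where $\mu$ ranges over probability vectors in $\mathbb R^3$.

**Lemma 6.2.** *There are points $p_1,p_2,p_3$, of norm at most $1$ and forming a triangle of perimeter at most $1$, such that $\sum_i\langle f(S_i),p_i\rangle=\sqrt{V(\pi)}$.*

*Proof.* We may assume $V=V(\pi)>0$. Fix an optimal $\mu$, and read indices modulo $3$. The three forces sum to zero, so there are vectors $c_i$ with $f(S_i)=c_{i+1}-c_{i+2}$ and $\sum_i\mu_ic_i=0$. The variance identity gives $\sum_i\mu_i\|c_i\|^2=V$.

Choose $p_1=0$ and $p_{i-1}-p_{i+1}=\mu_ic_i/\sqrt V$ for all $i$. This is consistent because the right sides sum to zero. By Cauchy–Schwarz, the perimeter is $\sum_i\mu_i\|c_i\|/\sqrt V\le1$. Finally,
$$\sum_i\langle f(S_i),p_i\rangle=\sum_i\langle c_i,p_{i-1}-p_{i+1}\rangle=\sqrt V.\qquad∎$$

**Theorem 6.3.** *Fix a network, masses and unit vectors. Suppose that $4V(\pi)\ge\gamma^2$ for every balanced partition $\pi$. Then $\underline L(F_n)\ge\Omega(n^{\gamma-2})$ as $n\to\infty$.*

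*Proof.* View a polynomial that has degree one in every group as a tensor, with one register for each end of each edge. Put $R=\sum_ew_e$. Place the tail register of $e$ at $Ru_e$ and its head register at $-Ru_e$.

Let $\mathcal P$ consist of these points, together with the points given by Lemma 6.2 for all balanced partitions. This set does not depend on $n$. Take $\Phi$ and $c$ from Theorem 4.1. The tensor $F_n$ is a product of wires of length $2R$, so
$$\Phi(F_n)=n^{2cR^2}.$$

Let $s=\underline L(F_n)\ge1$. For a balanced $\pi$ with points $p_1,p_2,p_3$, let $U_\pi$ be the Kronecker product of the following tensors:

- the tensor $\sum_{j\le s}e_j\otimes e_j\otimes e_j$, placed at $p_1,p_2,p_3$;
- for each end of an edge $e$ at a gate of $S_i$, a wire of dimension $n^{w_e}$ from $p_i$ to the position of that end.

The inner sum for $\pi$ in Lemma 6.1 is a restriction of $U_\pi$. To see this, apply to the $i$-th group of registers at $p_i$ the functional that sends $e_j\otimes e_\tau$ to the coefficient of the monomial $\tau$ in $g_{\pi,j,i}$. Now $F_n$ is a limit of polynomials $[G]_{[d]}$ with $L(G)\le s$. Hence it is a degeneration of $\bigoplus_\pi U_\pi$.

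For a unit vector $u$ and $\|p\|\le1$, concavity of the square root gives
$$\|Ru-p\|\le R-\langle u,p\rangle+\frac1{2R}.$$
Multiply by $w_e$ and sum over all ends of edges. The weighted length of the wires of $U_\pi$ is therefore at most
$$2R^2-\sum_i\langle f(S_i),p_i\rangle+1\le2R^2-\gamma/2+1.$$
There are at most $3^d$ partitions. Using Lemma 4.2, we get
$$n^{2cR^2}\le3^d\,(3\sqrt s)^c\,n^{c(2R^2-\gamma/2+1)}.$$
Rearranging gives $s\ge\Omega(n^{\gamma-2})$. ∎

## 7 A Ring with a Narrow Neck

### 7.1 A Curve in Three Dimensions

Set
$$\beta_0=\sqrt{0.4905},\qquad a=\sqrt{0.2595},\qquad a'=\sqrt7/8.$$
We define continuous functions $p:\mathbb R/\mathbb Z\to\mathbb R\times\mathbb C$ and $\beta:\mathbb R/\mathbb Z\to[0,\beta_0]$. The parameter circle is divided into two arcs.

- On the *loop*, $p=(a,\frac12\exp(\mathrm i\theta))$ and $\beta=\beta_0$, with $\theta$ running uniformly from $0$ to $2\pi$.
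- On the *detour*, $p$ moves straight from $(a,\frac12)$ to $(-a',\frac12)$ and then to $(-a',\frac38)$, with $\beta=\beta_0$. Then $p$ stays fixed while $\beta$ falls to $0$, rests there on an interval around the parameter $0$, and rises back to $\beta_0$. Finally, $p$ retraces its path.

We have $\|p\|^2+\beta^2\le1$ everywhere, and $\|p\|^2+\beta^2=\frac14$ near the parameter $0$. Let $\nu$ be the uniform probability measure on the loop.

Let $S$ be a finite union of arcs. Its endpoints $z_j$ get alternating signs $\epsilon_j$, with $+1$ at the end of an arc and $-1$ at its start. Define
$$\mathcal E(S)=\Big\|\sum_j\epsilon_jp(z_j)\Big\|^2+\sum_j\beta(z_j)^2.$$

**Lemma 7.1.** *If $x=\nu(S)\in(0,1)$, then $\mathcal E(S)\ge0.961+\sin^2\pi x$.*

*Proof.* Call an endpoint *weak* if $\beta<\beta_0$ there. The weak endpoints lie in one arc of measure zero on which $p$ is constant. Deleting two consecutive weak endpoints preserves $x$ and does not increase $\mathcal E$. So we may assume that at most one endpoint is weak.

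If at least four endpoints are not weak, then $\mathcal E\ge4\beta_0^2=1.962$ and we are done. Otherwise there are two endpoints, or there are four and exactly one is weak. Since $0<x<1$, at least one endpoint lies on the loop.

*Two endpoints.* One of them has $p=(a,\frac12\exp(\mathrm i\theta))$. The other has $p=(\xi,\rho\exp(\mathrm i\theta'))$, where $\frac38\le\rho\le\frac12$ and $\theta-\theta'\equiv\pm2\pi x$.

If $\rho=\frac12$, then neither is weak, and
$$\mathcal E\ge2\beta_0^2+\sin^2\pi x=0.981+\sin^2\pi x.$$
If $\rho<\frac12$, then $\xi=-a'$, and
$$\mathcal E\ge\beta_0^2+(a+a')^2+(\tfrac12+\rho)^2-2\rho\cos^2\pi x\ge\tfrac{13}8+2aa'-\cos^2\pi x.$$
This suffices, because $2aa'>0.336$.

*Four endpoints, three of them on the loop.* The first coordinate of the signed sum is $\pm(a+a')$, and $a+a'>\beta_0$. Hence $\mathcal E\ge4\beta_0^2$.

*Four endpoints, two or three of them on the detour.* The endpoints on the detour are consecutive, so their signs alternate. Replace the complex coordinate of each of them by $\frac12$. Each increases by at most $\frac18$, so the signed sum changes by at most $\frac14$.

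After the replacement, two consecutive endpoints cancel. The complex coordinates of the remaining two differ by a chord of length $\sin\pi x$. So the original complex coordinate has modulus at least $\sin\pi x-\frac14$, and its squared modulus is at least $\sin^2\pi x-\frac12$. Therefore
$$\mathcal E\ge3\beta_0^2-\tfrac12+\sin^2\pi x=0.9715+\sin^2\pi x.\qquad∎$$

### 7.2 Adding Orthogonal Directions

We now realize $\mathcal E$, approximately, as a squared norm.

**Lemma 7.2.** *For every $K$ there is a continuous map $v$ from $\mathbb R/\mathbb Z$ to the unit ball of a Hilbert space, with $\|v\|\le\frac12$ near $0$, that has the following property. If $S$ is a union of at most $K$ arcs and $x=\nu(S)\in[0.001,0.999]$, then*
$$\Big\|\sum_j\epsilon_jv(z_j)\Big\|^2\ge0.96095+\sin^2\pi x.$$

*Proof.* For a small $\ell>0$, set
$$v(z)=\big(p(z),\ \beta(z)\,\ell^{-1/2}\mathbf 1_{[z,z+\ell]}\big)\in\mathbb R^3\oplus L^2(\mathbb R/\mathbb Z).$$
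This map is continuous and satisfies the norm bounds. Below, $o(1)$ refers to $\ell\to0$ and is uniform in $S$.

Group the endpoints of $S$ into *clusters*, which are maximal runs with consecutive gaps at most $\ell$. Each cluster has diameter at most $2K\ell$. Form $S'$ by deleting each cluster of even size and keeping only the first endpoint of each cluster of odd size. Then $\nu(S')=x+o(1)$. By uniform continuity, the signed sums of $p$ for $S$ and $S'$ differ by $o(1)$.

The $L^2$ contributions of different clusters have disjoint supports. For an odd cluster, the function $g=\sum_j\epsilon_j\mathbf 1_{[z_j,z_j+\ell]}$, summed over the cluster, is integer valued and has integral $\pm\ell$. Hence $\int g^2\ge\int|g|\ge\ell$. The cluster therefore contributes at least $\beta(z)^2-o(1)$ to the squared norm, where $z$ is its first endpoint.

The squared norm is thus at least $\mathcal E(S')-o(1)$. Apply Lemma 7.1 to $S'$ and take $\ell$ small enough. ∎

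### 7.3 The Network

Fix $t=10^5$, and let $d>t+1$ be a sufficiently large constant. The gates $1,\dots,d$ are read modulo $d$. Each gate $i$ has a *short* edge to $i+1$ and a *long* edge to $i+t$. The long edges with $d-t<i\le d$ have weight $\frac12$. All other edges have weight $1$.

**Theorem 7.3.** *The polynomial of this network satisfies $\underline L(F_n)\ge\Omega(n^{1.4002t-2})$.*

*Proof.* Take $v$ from Lemma 7.2 with $K=t^2$, and write $v_i=v(i/d)$. Gate $i$ corresponds to the arc $((i-1)/d,\,i/d]$, and its mass is the $\nu$-measure of that arc. For large $d$, every mass is at most $\frac12$, and $\|v_i\|$ is at most the weight of the long edge leaving $i$.

Give each edge its own new coordinate direction, orthogonal to everything else. For a short edge, let $u_e$ be that direction. For the long edge leaving $i$, let $w_eu_e$ be $v_i$ plus the multiple of its own direction that makes $u_e$ a unit vector. These finitely many vectors span a Euclidean space.

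We claim that every set $S$ of gates with mass $x\in[0.001,0.999]$ satisfies
$$\|f(S)\|^2\ge t^2(0.9609+\sin^2\pi x).\tag{1}$$
If $S$ consists of more than $t^2$ runs of consecutive gates, the short edges alone give $\|f(S)\|^2>2t^2$.

Otherwise, write $\chi_i=\mathbf 1_S(i)$. The projection of $f(S)$ to the Hilbert space of Lemma 7.2 is
$$\sum_i(\chi_i-\chi_{i+t})v_i=\sum_i(\chi_i-\chi_{i+1})\sum_{j=0}^{t-1}v_{i-j}.$$
At most $2t^2$ of the outer terms on the right are nonzero. By uniform continuity of $v$, this vector differs from $t\sum_i(\chi_i-\chi_{i+1})v_i$ by $o(1)$ as $d\to\infty$, uniformly in $S$. The last sum is the signed sum of Lemma 7.2 for the union of the arcs of $S$. This proves (1) for large $d$.

Now let $\pi$ be balanced, with masses $x_1,x_2,x_3$.

Suppose first that some mass is below $0.001$. Then another one, say $x_1$, lies in $[0.4995,0.5]$. Taking $\mu=(0,\frac12,\frac12)$ in the definition of $V$ and using (1) gives $4V(\pi)\ge1.9608\,t^2$.

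Otherwise, choose points $\zeta_1,\zeta_2,\zeta_3$ on the unit circle so that the arc between $\zeta_{i+1}$ and $\zeta_{i+2}$ has length $2\pi x_i$. No arc is longer than $\pi$, so $\sum_i\mu_i\zeta_i=0$ for some probability vector $\mu$. The triangle inequality gives $\mu_i\le\frac12$ for each $i$, and so $\sum_i\mu_{i+1}\mu_{i+2}\ge\frac14$. The variance identity gives
$$1=\sum_i\mu_{i+1}\mu_{i+2}|\zeta_{i+1}-\zeta_{i+2}|^2=4\sum_i\mu_{i+1}\mu_{i+2}\sin^2\pi x_i.$$
Together with (1), these yield $4V(\pi)\ge1.9609\,t^2$.

In both cases $4V(\pi)\ge(1.4002\,t)^2$, and Theorem 6.3 applies. ∎

## 8 Applications to Sparse Systems

### 8.1 The Sparsity Pattern

For $0\le i\le d$, let $E_i$ be the set of edges that pass over the gap between gates $i$ and $i+1$, so that $E_0=E_d$. Each $E_i$ has $t+1$ edges. The neck $E_0$ has total weight $t/2+1$, so it has $r=n^{t/2+1}$ labelings.

Let $T_i(y)$ have rows indexed by labelings of $E_i$ and columns indexed by labelings of $E_{i-1}$. An entry is zero if the two labelings disagree on a common edge. Otherwise it is the variable of gate $i$ determined by the two labelings. Each $T_i$ has at most $n^{t+3}$ nonzero entries. The $r\times r$ matrix $M(y)=T_d\cdots T_1$ has degree $d$ and satisfies
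$$\operatorname{tr}M=F_n.$$

Build a weighted digraph as follows.

1. Take layers $0,\dots,d$, with arcs from layer $i-1$ to layer $i$ given by $T_i$.
2. Add $r^2=n^{t+2}$ arcs from layer $0$ to layer $d$, weighted by the entries of $I-D$. Here $D$ is a matrix of new variables.
3. Add a *return arc* of weight $1$ from each vertex of layer $d$ to the corresponding vertex of layer $0$.
4. Replace each vertex by binary trees of arcs of weight $1$, so that all in-degrees and out-degrees are at most $2$.

The result has $O(n^{t+3})$ vertices. Given $N$, take the largest square $n$ for which it has at most $N$ vertices, and pad with isolated vertices. Then $n^{t+3}=\Omega(N)$.

Let $B(y,D)$ be the weighted adjacency matrix. We define $\mathcal G_N$ by the pattern of $I-B$, which has at most three positions in each row and column.

Without the return arcs the digraph is acyclic, and its matrix of path sums from layer $0$ to layer $d$ is $M+I-D$. The matrix determinant lemma therefore gives
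$$\det(I-B)=\det\big(I_r-(M+I_r-D)\big)=\det(D-M(y)).\tag{2}$$

### 8.2 Proofs of the Main Theorems

*Proof of Theorem 2.3.* For $\mathcal G_N$, apply Lemma 5.2 to the affine map $(y,D)\mapsto I-B$. For $\mathcal S_N$, apply it to the map with $A=I-B$ and $\Delta=\Delta'=0$.

By (2), in both cases we obtain a nonzero polynomial $\tilde Q(y,D)$ that vanishes wherever $D-M(y)$ is singular, with $\underline L(\tilde Q)\le\underline L(Q)$. Theorems 5.4 and 7.3 now give
$$4^d\underline L(Q)\ge\underline L(M)\ge\underline L(F_n)\ge\Omega(n^{1.4002t-2}).$$
Here $d$ is a constant, and $1.4002t-2>1.4001(t+3)$ for $t=10^5$. Hence $\underline L(Q)\ge\Omega(N^{1.4001})$. ∎

*Proof of Theorems 2.1 and 2.2.* By Lemma 5.1 and Theorem 2.3, $4s\ge\Omega(N^{1.4001})$. Thus $s\ge N^{1.4}$ for large $N$. ∎

### 8.3 Testing Singularity

**Corollary 8.1.** *For large $N$, every algebraic computation tree over $\mathbb C$, with tests for zero, that decides whether a matrix in $\mathcal G_N$ is singular has depth at least $N^{1.4}$.*

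*Proof.* Let the depth be $s$, and consider the path followed by a generic matrix. It ends with the answer "nonsingular". Keep numerators and denominators along this path, as in Lemma 5.1. Let $Q$ be the product of the numerators of all divisors and of all tested values that are not identically zero.

Then $Q\ne0$ and $L(Q)\le4s$. Every matrix with $Q\neq0$ follows this path, so $Q$ vanishes on all singular matrices. Apply Theorem 2.3. ∎
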